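\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbf H}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}

\title[Products and ratios of sum sets]{Products and ratios of sum sets and near-optimal extremal sum-product estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Roche-Newton and Zhelezov conjectured that a set $A\subset\C$ with $|(A+A)/(A+A)|\ll|A|^2$ satisfies $|A+A|\ll|A|$. We prove that it satisfies $|A+A|\le|A|^{1+o(1)}$. The main tool says that multiplication by $A+A$ or $A-A$ expands every set of polynomial size by a factor $|A|^{1-o(1)}$. This also gives $|A(A+A)|\ge|A|^{2-o(1)}$.
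\end{abstract}

\maketitle

\section{Introduction}

A recurring task in sum-product theory is to show that a set built from a finite set $A$ by mixing addition and multiplication is much larger than $A$. For a few such sets the right exponent is known. If $A$ is real and $|A|\ge2$, then\footnote{We never divide by zero. Logarithms are natural, $\log^+=\max(\log,0)$, and $X\ll Y$ means $X\le CY$ for an absolute constant $C$.}
\[
\left|\frac{A-A}{A-A}\right|\gg|A|^2,\qquad
\left|\frac{A+A}{A+A}\right|\gg|A|^2,\qquad
|(A\pm A)(A\pm A)|\gg\frac{|A|^2}{\log|A|},
\]
by work of Ungar \cite{ungar}, Balog and Roche-Newton \cite{BORN}, and Roche-Newton and Rudnev \cite{RR} respectively. Arithmetic progressions attain the exponent $2$ in each case. Roche-Newton and Zhelezov \cite{RNZ} asked which other sets do so, and proposed the following answer.

\begin{conjecture}\label{conj}
If $A\subset\C$ and $\left|\frac{A+A}{A+A}\right|\ll|A|^2$, then $|A+A|\ll|A|$.
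\end{conjecture}

Under this hypothesis they proved that $|A+A|\ll|A|^2\exp(-C\log^{1/3-\eps}|A|)$, by bounding the multiplicative energy of $A+A$. For real sets, Shkredov and Zhelezov \cite{SZ} showed that this energy is at most $|A|^{6-c}$ for a small $c>0$, which gives $|A+A|\ll|A|^{2-c/4}$. More is known for a real difference set $D=A-A$. Shkredov \cite{Sh} proved that, up to logarithmic factors,
\begin{equation}\label{shk}
|D/D|\gg|D|^{3/4}|A|^{3/4},\qquad |DD|\gg|D|^{5/6}|A|^{1/2},
\end{equation}
so that $|D/D|\ll|A|^2$ forces $|D|\le|A|^{5/3+o(1)}$. These are the strongest results towards the conjecture that we know of. We obtain the conjectured exponent.

\begin{theorem}\label{structure}
There is an absolute constant $C$ such that the following holds. Let $A\subset\C$ with $|A|=n\ge3$, and let $S$ be $A+A$ or $A-A$. Then each of the sets $S/S$, $SS$ and $A(S+S)$ has at least
\[
|A||S|\exp\left(-C\sqrt{\log n}\,\log\log n\right)
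\]
elements. In particular, if one of them has size $O(|A|^2)$, then $|S|\le|A|^{1+o(1)}$.
\end{theorem}

For $S/S$ and $SS$, this is sharp up to the exponential factor for both arithmetic and geometric progressions. It implies that $|S/S|,|SS|\ge|S|^{3/2-o(1)}$. The exponents given by \eqref{shk} are $9/8$ and $13/12$, and Shkredov observed that $3/2$ cannot be exceeded. For $A(A+A+A+A)$, the conclusion in \cite{RNZ} was $|A+A|\ll|A|^{3/2}$.

Theorem \ref{structure} comes from a statement about multiplying an arbitrary set by a difference set. By the \emph{pinned difference sets} of $A$ and $B$ we mean the sets $A-b$ with $b\in B$ and the sets $B-a$ with $a\in A$.

\begin{theorem}\label{expand}
There is an absolute constant $C$ such that the following holds. Let $A,B\subset\C$ with $|A|=|B|=n\ge3$, and let $Z\subset\C^*$ be finite and non-empty. Then some pinned difference set $T$ of $A$ and $B$ satisfies
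\[
|TZ|\ge n|Z|\exp\left(-C\sqrt{\log n}\,\log\log(n|Z|)\right).
\]
In particular, the same lower bound holds for $|(A-B)Z|$.
\end{theorem}

This determines the exponent for several other expanders.

\begin{cor}\label{cor}
Let $A\subset\C$ and fix a sign $\pm$.
\begin{enumerate}
\item There is $a\in A$ with $|A(A\pm a)|\ge|A|^{2-o(1)}$. Hence $A(A\pm A)$ and $AA\pm AA$ have at least $|A|^{2-o(1)}$ elements.
\item For fixed $m$, the product of $m$ copies of $A\pm A$ has at least $|A|^{m-o(1)}$ elements.
\end{enumerate}
\end{cor}

Arithmetic progressions show that these exponents are optimal. For $A(A\pm A)$, the earlier exponents are slightly above $3/2$; see \cite{MRS,Bloom}. For three copies of $A-A$ the exponent $17/8$ was obtained in \cite{BRZ}, and for rational sets unbounded growth with $m$ follows from \cite{HRZ}. Closely related statements are false. The sum-product conjecture fails over the reals \cite{BSSZ}, as do the corresponding conjectures for $AA+A$ and $A(A+1)$ \cite{RSW}. Also, $(A+B)(A+B)$ can have size $|A|^{2-c(\alpha)}$ when $|B|\approx|A|^\alpha$ with $\alpha<1$ \cite{FHZ}.

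The arithmetic input is the next theorem. The \emph{rank} of a group $\Gamma\subset\C^*$ is the dimension of $\Gamma\otimes\mathbb Q$.

\begin{theorem}\label{cosets}
Let $K,r\ge1$, let $A,B\subset\C$ with $|A|=|B|=n$, and let $\Gamma\subset\C^*$ be a group of rank at most $r$. If the non-zero elements of each pinned difference set of $A$ and $B$ lie in at most $K$ cosets of $\Gamma$, then $n\ll Kr^{140}$.
\end{theorem}

We follow the overall plan of \cite{RNZ}: having few products leads to a group of small rank, and a difference set does not fit into such a group. Both steps are carried out differently. The Subspace Theorem, used in \cite{RNZ}, requires rank at most $c\log n$, whereas Theorem \ref{cosets} allows rank $n^c$. Its proof builds on an idea from OpenAI's proof of the weak pinned distance conjecture \cite{OAI}. That idea is to write $\log|x-y|_v$ as an integral over scales, and to deduce from the product formula that large fibres are equidistributed. The argument in \cite{OAI} concerns fibres of the distance function and gives no rate. Here the fibres come from cosets of $\Gamma$, and the losses must be polynomial in $r$. In place of Freiman's theorem we prove an elementary covering lemma, Lemma \ref{cover}, which remains useful when the doubling is a large power of $n$. Cohen and Zakharov \cite{CZ} proved a structure theorem for this range in $\mathbb F_2^d$, by a different method.

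We do not prove Conjecture \ref{conj} in its exact form, nor do we improve the energy bound of \cite{SZ}. Some unbounded loss is necessary in Theorem \ref{expand}, because the exact conjecture is false for $SS$ and $A(S+S)$.

Section 2 contains the proofs of Theorems \ref{cosets} and \ref{expand}, followed by the example behind the last remark. Theorem \ref{structure} and Corollary \ref{cor} are deduced in section 3.

\section{Multiplicative structure of sum and difference sets}

\subsection{Proof of Theorem \ref{cosets}}

We first fix notation for a number field $\mathbb K$. For each place $v$, let $|\cdot|_v$ extend the usual or the $p$-adic absolute value on $\mathbb Q$, and put $d_v=[\mathbb K_v:\mathbb Q_v]/[\mathbb K:\mathbb Q]$. The archimedean weights $d_v$ sum to $1$, and the product formula says that $\sum_vd_v\log|\gamma|_v=0$ for $\gamma\in\mathbb K^*$. Put $\lambda_v=2$ for archimedean $v$ and $\lambda_v=1$ otherwise, so that $|x+y|_v\le\lambda_v\max(|x|_v,|y|_v)$.

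For a finitely supported real vector $z=(z_v)$, write $\|z\|_1=\sum_vd_v|z_v|$. Let $\ell(\gamma)=(\log|\gamma|_v)_v$. By the product formula, for $\gamma\ne0,1$,
\begin{equation}\label{height}
\sum_vd_v\log^+\frac1{|1-\gamma|_v}=\sum_vd_v\log^+|1-\gamma|_v\le\|\ell(\gamma)\|_1+1.
\end{equation}
A \emph{scale} is a pair $s=(v,t)$ with $t>0$, and $\int\cdots ds$ stands for $\sum_vd_v\int\cdots dt/t$.

\begin{lemma}\label{kernel}
For each place $v$ there are non-increasing functions $\kappa_v,\varphi_v:[0,\infty)\to[0,1]$, vanishing on $(1,\infty)$, with the following properties. Write $\kappa_s(x,y)=\kappa_v(|x-y|_v/t)$ and $\varphi_s(x,y)=\varphi_v(|x-y|_v/t)$.
\begin{enumerate}
\item If $v$ is non-archimedean, then $\kappa_v=\varphi_v=\one_{[0,1]}$. If $v$ is archimedean, then $\kappa_v(u)\ge1-4u$, and $\varphi_v=1$ on $[0,1/2]$.
\item The kernel $\kappa_s$ is positive semidefinite. It therefore defines a seminorm $\|\nu\|_s^2=\iint\kappa_s\,d\nu\,d\nu$ on finitely supported signed measures on $\mathbb K$.
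\item We have $\left|\int\varphi_s(x,y)\,d\nu(y)\right|\le3\|\nu\|_s$ for all $x$ and $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $v$ is non-archimedean, then $|x-y|_v\le t$ is an equivalence relation, and $\|\nu\|_s^2$ is the sum of the squared masses of its classes. Otherwise, embed $\mathbb K$ in $\C$ according to $v$. Let $g_x$ and $g_x'$ be the indicator functions of the discs about $x$ of radii $t/4$ and $3t/4$, both divided by $(\pi t^2/16)^{1/2}$. Their norms in $L^2(\C)$ are $1$ and $3$. Take $\kappa_s(x,y)=\langle g_x,g_y\rangle$ and $\varphi_s(x,y)=\langle g_x',g_y\rangle$. Then (1) is elementary and $\|\nu\|_s=\|\int g_y\,d\nu(y)\|_2$, so (3) is the Cauchy-Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cosets}]
Put
\[
\tau=10^{-5}r^{-1},\qquad\delta=cr^{-5},\qquad\eps=\delta^4,
\]
where $c>0$ is a small absolute constant. Implied constants will not depend on $c$. We assume that $K\le\eps^7n$ and derive a contradiction. Step 4 shows that points in a common coset are equidistributed at all but the finest scales. Steps 5 and 6 use this to obtain incompatible bounds for the height of their ratios.

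\medskip
\textbf{Step 1. Setting up.} Let $\mathcal R$ be the $\mathbb Q$-algebra generated by $A\cup B$ and the reciprocals of the non-zero differences of its elements. By the Nullstellensatz, $\mathcal R$ has a homomorphism onto a number field $\mathbb K$, and this map is injective on $A\cup B$. Replacing $\Gamma$ by the image of $\Gamma\cap\mathcal R^*$ preserves the hypotheses. So we may assume that $A,B,\Gamma\subset\mathbb K$.

Let $\alpha$ and $\beta$ be the uniform measures on $A$ and $B$, and let $\mu=(\alpha+\beta)/2$. Choose $x$ uniformly from the disjoint union of $A$ and $B$, and $y$ uniformly from the other side. Conditioning on either point will include conditioning on its side. Both points have law $\mu$, and given either one, the law of the other is at most $2\mu$.

For $\eps^3\le\eta<1$, let $\rho_v(\eta)$ be the least radius of a closed $v$-adic disc, centred in $A\cup B$, with $\mu$-measure at least $\eta$. The atoms of $\mu$ are at most $1/n<\eta$. Hence $\rho_v(\eta)$ is positive, and it equals $1$ for all but finitely many $v$. By definition,
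\begin{equation}\label{near}
\PP\big(|x-y|_v<\rho_v(\eta)\mid x\big)\le2\eta,
\end{equation}
and the same holds given $y$. For $\eta\le\tau$ put
\[
R_v=\rho_v(1-\tau),\qquad W(\eta)=\sum_vd_v\log\frac{R_v}{\rho_v(\eta)},\qquad W=W(\tau).
\]
If $v$ is archimedean, the points of $A\cup B$ in a disc of radius $R_v$ can be covered by at most $(1+2R_v/\rho_v(\tau))^2$ open discs of radius $\rho_v(\tau)$ centred in $A\cup B$. Each has measure less than $\tau$, so $R_v/\rho_v(\tau)\ge64$. Thus $W\ge\log64$.

Let $V$ be the real span of $\ell(\Gamma)$, so that $\dim V\le r$. By Auerbach's lemma, $(V,\|\cdot\|_1)$ has a basis of unit vectors $u_i$ whose coordinate functionals $\xi_i$ have norm $1$. Choose finitely supported weights $w_v\ge d_v\sum_i|u_{i,v}|$ with $\sum_vw_v=r$. Then, for $z\in V$,
\begin{equation}\label{auer}
d_v|z_v|\le w_v\|z\|_1,\qquad\|z\|_1\le\sum_i|\xi_i(z)|.
\end{equation}
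The \emph{weight} of a set of places will mean the sum of its $w_v$.

Call $(x,y)$ \emph{$\eta$-good} if the places with $|x-y|_v<\rho_v(\eta)$ have weight at most $1/10$. This forces $x\ne y$. By \eqref{near} and Markov's inequality,
\begin{equation}\label{good}
\PP\big((x,y)\text{ is not $\eta$-good}\mid x\big)\le20r\eta,
\end{equation}
and the same holds given $y$. Call $y$ and $y'$ \emph{$\eta$-partners at $x$} if $(x,y)$ and $(x,y')$ are $\eta$-good and
\[
\gamma:=\frac{y'-x}{y-x}\in\Gamma.
\]
Note that $|1-\gamma|_v=|y-y'|_v/|x-y|_v$.

An \emph{$\eta$-partition} divides, for each $x$, the points $y$ with $(x,y)$ $\eta$-good into at most $3K$ blocks of mutual $\eta$-partners. The \emph{coset partition}, according to the coset of $y-x$, has at most $K$ blocks for each $x$. Given an $\eta$-partition, let $\G$ be the event that $(x,y)$ is $\eta$-good. On $\G$, let $F$ be the block containing $y$, let $\nu_F$ be the uniform measure on $F$, and choose $y'$ from $\nu_F$. Given $x$ and $F$, the points $y$ and $y'$ are independent and identically distributed. Moreover,
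\begin{equation}\label{diag}
\PP(\G\text{ and }y=y')\le3K/n\le3\eps^7.
\end{equation}

\medskip
\textbf{Step 2. No point is far away.} Let $o_v$ be the centre of a disc of radius $R_v$ and measure at least $1-\tau$. Put $f_v(x)=\log^+(|x-o_v|_v/R_v)$ and $f(x)=\sum_vd_vf_v(x)$. We claim that $f(x)\ll W$ for \emph{every} $x$.

Fix $x$. We have $\PP(f_v(y)>0\mid x)\le2\tau$ for each $v$. By \eqref{good} and Markov's inequality, at least $n/2$ points $y$ have the following three properties: $(x,y)$ is $\tau$-good; the places with $f_v(y)>0$ have weight at most $1/10$; and these places contribute at most $f(x)/10$ to $f(x)$. Since $n/2>K$, two distinct such points $y,y'$ are $\tau$-partners at $x$.

Outside a set of places of weight at most $2/5$, we have $|x-y|_v,|x-y'|_v\ge\rho_v(\tau)$ and $|y-y'|_v\le\lambda_vR_v$. At such places $|\gamma|_v^{\pm1}\le\lambda_v^2R_v/\rho_v(\tau)$. By \eqref{auer},
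\[
\|\ell(\gamma)\|_1\le W+\log4+\tfrac25\|\ell(\gamma)\|_1,
\]
so $\|\ell(\gamma)\|_1\ll W$. Whenever $f_v(y)=f_v(y')=0$, the triangle inequality gives
\[
f_v(x)\le2\log\lambda_v+\log^+\frac1{|1-\gamma|_v}.
\]
These places contribute at least $\frac45f(x)$ to $f(x)$, so the claim follows from \eqref{height}.

Consequently, for all $x,y\in A\cup B$ and $\eps^3\le\eta\le\tau$,
\begin{equation}\label{far}
\sum_vd_v\log^+\frac{|x-y|_v}{R_v}\ll W,\qquad
\int_{t\ge\rho_v(\eta)}\big(1-\kappa_s(x,y)\big)\,ds\ll W(\eta).
\end{equation}
Also, any two $\eta$-partners satisfy
\begin{equation}\label{sup}
\|\ell(\gamma)\|_1\ll W(\eta).
\end{equation}
Indeed, by \eqref{far}, the places where $|x-y|_v,|x-y'|_v\ge\rho_v(\eta)$ contribute $O(W(\eta))$. By \eqref{auer}, the others contribute at most $\frac15\|\ell(\gamma)\|_1$.

\medskip
\textbf{Step 3. The finer scales.} Write $q_s=\|\mu\|_s^2$. We claim that for $\eps^3\le\eta\le\tau$,
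\begin{equation}\label{fine}
I(\eta):=\int_{\rho_v(\eta)\le t<\rho_v(\tau)}q_s\,ds\ll W,\qquad W(\eta)\ll\eta^{-2}W.
\end{equation}
Use the coset $\tau$-partition, and let $t<\rho_v(\tau)$. On $\G$, let $\nu_s$ be the restriction of $\nu_F$ to the points at $v$-adic distance more than $t$ from $x$. Off $\G$, put $\nu_s=0$. By \eqref{near} and \eqref{good}, both taken given $y$, we have $\E\nu_s\ge\mu/2$ pointwise. Since $\kappa_s$ is non-negative and positive semidefinite,
\[
\tfrac14q_s\le\|\E\nu_s\|_s^2\le\E\|\nu_s\|_s^2\le\PP\big(\G\text{ and }|y-y'|_v\le t<|x-y|_v\big).
\]
If $y\ne y'$, the scales with $|y-y'|_v\le t<|x-y|_v$ have measure $O(W)$, by \eqref{height} and \eqref{sup}. Using \eqref{diag} for the case $y=y'$, we obtain
\[
I(\eta)\ll W+\eps^7W(\eta).
\]
On the other hand, if $t\ge\lambda_v^4\rho_v(\eta)$, then $\kappa_s\ge1/2$ on all pairs from a disc of measure at least $\eta$, and so $q_s\ge\eta^2/2$. Therefore
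\[
\eta^2\big(W(\eta)-W-\log16\big)\le2I(\eta).
\]
Since $\eps^7\le\eps\eta^2$ and $\eps$ is small, these two inequalities give \eqref{fine}.

\medskip
\textbf{Step 4. Blocks are equidistributed.} Write $\rho_v=\rho_v(\eps^3)$. We claim that every $\eps$-partition satisfies
\begin{equation}\label{equi}
\E\,\one_\G\int_{t\ge\rho_v}\|\nu_F-\mu\|_s^2\,ds\ll r\eps W.
\end{equation}
Put
\[
M(x,y)=\int_{t\ge\rho_v}\big(1-\kappa_s(x,y)\big)\,ds,\qquad
N(x,y)=\int_{t<\rho_v}\kappa_s(x,y)\,ds.
\]
For $x\ne y$, the substitution $t\mapsto t|x-y|_v$ gives
\[
M(x,y)-N(x,y)=\sum_vd_v\big(\log|x-y|_v-\log\rho_v+c_v\big),
\]
where $c_v=\int_0^\infty(\one_{t\ge1}-\kappa_v(1/t))\,dt/t$ is finite, and is zero for non-archimedean $v$. By the product formula, $M-N$ takes the same value on all pairs of distinct points.

The $v$-th integral in $N(x,y)$ is a non-negative, non-increasing, $1$-Lipschitz function of $\log|x-y|_v$. It vanishes when $|x-y|_v\ge\rho_v$. Also $|y-y'|_v\le\lambda_v\max(1,|\gamma|_v)|x-y|_v$. So, on $\G$ and for $y\ne y'$,
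\begin{align*}
M(x,y)-M(y,y')&=N(x,y)-N(y,y')\\
&\le\sum_{v:\,|x-y|_v<\rho_v}d_v\big(\big|\log|\gamma|_v\big|+\log\lambda_v\big).
\end{align*}
Each place occurs in this sum with probability at most $2\eps^3$. By \eqref{auer}, \eqref{sup} and \eqref{fine}, we have $d_v|\log|\gamma|_v|\ll w_v\eps^{-2}W$. When $y=y'$ we instead use \eqref{diag} and the bound $M(x,y)\ll\eps^{-6}W$, which follows from \eqref{far} and \eqref{fine}. Altogether,
\begin{equation}\label{up}
\int_{t\ge\rho_v}\E\,\one_\G\big(\kappa_s(y,y')-\kappa_s(x,y)\big)\,ds
=\E\,\one_\G\big(M(x,y)-M(y,y')\big)\le O(r\eps W).
\end{equation}

Now write $\kappa_s(y,\mu)=\int\kappa_s(y,\cdot)\,d\mu$ and
\[
g_s=2\kappa_s(y,\mu)-q_s-\kappa_s(x,y).
\]
Expanding the square shows that the integrand on the left of \eqref{up} equals
\[
\E\,\one_\G\|\nu_F-\mu\|_s^2+\E\,\one_\G g_s.
\]
Since $\E g_s=\frac14\|\alpha-\beta\|_s^2\ge0$, we have $\E\,\one_\G g_s\ge-\E\,\one_{\G^c}g_s$. It remains to bound the integral of $\E\,\one_{\G^c}g_s$ from above.

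For $t<\rho_v(\tau)$, use $g_s\le2\kappa_s(y,\mu)$ and \eqref{good} given $y$. This yields $\E\,\one_{\G^c}g_s\le40r\eps q_s$, whose integral is $O(r\eps W)$ by \eqref{fine}. For $t\ge\rho_v(\tau)$, use $g_s\le(1-q_s)+(1-\kappa_s(x,y))$. By \eqref{far}, the integral of this is $O(W)$ for all $x,y$, and $\PP(\G^c)\le20r\eps$. This proves \eqref{equi}.

A $\tau$-partition with at most $2K$ blocks for each $x$ extends to an $\eps$-partition, by grouping the remaining $\eps$-good pairs into cosets. So \eqref{equi} holds for such $\tau$-partitions too. From now on, $\G$, $F$ and $y'$ refer to the coset $\tau$-partition.

\medskip
\textbf{Step 5. Partners have small height.} We claim that
\begin{equation}\label{small}
\E\,\one_\G\|\ell(\gamma)\|_1\ll r^2\delta W.
\end{equation}
Define $R_v'$ by
\[
\log\frac{R_v'}{R_v}=\log\lambda_v+\delta^{-1}\,\E\log^+\frac{|x-y|_v}{R_v}.
\]
By \eqref{near} and Markov's inequality, $|x-y|_v$ lies in $J_v=[\rho_v(\delta),R_v'/\lambda_v]$ with probability at least $1-3\delta$. By \eqref{far} and \eqref{fine}, the set $\mathcal T$ of scales with $\rho_v(\delta)\le t\le R_v'$ has measure $O(\delta^{-2}W)$.

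Suppressing $x$ from the notation, write $z(y)=\ell(y-x)=\psi(y)+e(y)$, where
\[
\psi_v(y)=\int_{\rho_v(\delta)}^{R_v'}\big(1-\varphi_s(x,y)\big)\,\frac{dt}t.
\]
As a function of $\log|x-y|_v$, the coordinate $\psi_v$ has slope in $[0,1]$, and it has slope $1$ while $|x-y|_v\in J_v$. Hence $|e_v(y)-e_v(y')|\le|\log|\gamma|_v|$, and the left side vanishes if both $|x-y|_v$ and $|x-y'|_v$ lie in $J_v$. By \eqref{auer} and \eqref{sup},
\begin{equation}\label{err}
\E\,\one_\G\|e(y)-e(y')\|_1\ll r\delta W.
\end{equation}

Let a subscript $F$ denote the average over $F$, and note that $z(y)-z_F\in V$. Fix $i$. Split each block $F$ according to whether $\xi_i(z(y)-z_F)$ is positive, and let $F'$ be the part containing $y$. As the sign is constant on $F'$,
\begin{align*}
\E\,\one_\G|\xi_i(z(y)-z_F)|&=\E\,\one_\G|\xi_i(z_{F'}-z_F)|\\
&\le\E\,\one_\G\|e_{F'}-e_F\|_1+\E\,\one_\G\|\psi_{F'}-\psi_F\|_1.
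\end{align*}
The first term is $O(r\delta W)$, by Jensen's inequality and \eqref{err}. By Lemma \ref{kernel}(3), the second is at most
\[
3\,\E\,\one_\G\int_{\mathcal T}\big(\|\nu_{F'}-\mu\|_s+\|\nu_F-\mu\|_s\big)\,ds
\ll(\delta^{-2}W)^{1/2}(r\eps W)^{1/2}\le r\delta W.
\]
Here we used Cauchy-Schwarz and \eqref{equi} for both partitions. Summing over $i$ and applying \eqref{auer} gives $\E\,\one_\G\|z(y)-z_F\|_1\ll r^2\delta W$. Since $\ell(\gamma)=z(y')-z(y)$, this proves \eqref{small}.

\medskip
\textbf{Step 6. Partners have large height.} Let $p_s$ be the $\nu_F$-measure of the closed disc of radius $t$ about $x$. Given $x$ and $F$, the mean of $\|\ell(\gamma)\|_1$ is $2\int p_s(1-p_s)\,ds$.

Let $\mathcal U$ be the set of scales with $\lambda_v^2\rho_v(\tau)\le t<R_v/\lambda_v$. Its measure lies between $W-\log8\ge W/2$ and $W$. Let $D_v$ be a disc of radius $\rho_v(\tau)$ and measure at least $\tau$. Suppose that $s\in\mathcal U$ and $x\in D_v$, and put $s'=(v,\lambda_vt)$. Then $\varphi_s(x,\cdot)=1$ on $D_v$. Since $\lambda_vt<R_v$, the function $\varphi_{s'}(x,\cdot)$ vanishes on a set of $\mu$-measure at least $\tau$. The indicator of the disc of radius $t$ about $x$ lies between these two functions. So Lemma \ref{kernel}(3) gives
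\[
p_s\ge\tau-3\|\nu_F-\mu\|_s,\qquad1-p_s\ge\tau-3\|\nu_F-\mu\|_{s'},
\]
and therefore
\[
p_s(1-p_s)\ge\tau^2-3\|\nu_F-\mu\|_s-3\|\nu_F-\mu\|_{s'}.
\]
By \eqref{good}, $\PP(\G\text{ and }x\in D_v)\ge\tau/2$. Integrating over $\mathcal U$, and using Cauchy-Schwarz and \eqref{equi}, we find that
\[
\E\,\one_\G\|\ell(\gamma)\|_1\ge\tfrac12\tau^3W-O(\sqrt{r\eps}\,W).
\]
Together with \eqref{small}, this gives $10^{-15}r^{-3}=\tau^3\ll r^2\delta=cr^{-3}$, which is false for small $c$. Hence $n<K\eps^{-7}=c^{-28}Kr^{140}$.
\end{proof}

\subsection{Proof of Theorem \ref{expand}}

To apply Theorem \ref{cosets}, we need to cover sets with few products by cosets of one group, with almost no loss in the number of cosets.

\begin{lemma}\label{cover}
Let $n\ge3$ and $1\le K\le n$, and let $Z\subset\C^*$ be finite and non-empty. Let $T_1,\dots,T_{2n}\subset\C^*$ satisfy $|T_i|\le n$ and $|T_iZ|\le K|Z|$. Then there is a group $\Gamma\subset\C^*$ of rank at most $R$ such that every $T_i$ lies in at most $KR$ cosets of $\Gamma$, where
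\[
R=\exp\left(C\sqrt{\log n}\,\log\log(n|Z|)\right)
\]
and $C$ is an absolute constant.
\end{lemma}

The proof uses Shannon entropy $\HH$. We write $h(p)$ for the binary entropy function, which satisfies $p\log(1/p)\le h(p)\le p\log(e/p)$.

Let $\Omega$ be a finite set and $Y:\Omega\to\mathbb R^d$ a map. Choose $\omega_1,\dots,\omega_m\in\Omega$ uniformly and independently, and put $\Sigma=\sum_jY(\omega_j)$. For a partition $\mathcal P$ of $\Omega$, let $P_j$ be the cell containing $\omega_j$. Let $V(\mathcal P)$ be the span of the vectors $Y(\omega)-Y(\omega')$ with $\omega,\omega'$ in a common cell. The next lemma says that, while this span is large, $\mathcal P$ has a refinement which can largely be read off from $\Sigma$.

\begin{lemma}\label{split}
Let $m\ge2$, $L\ge e$, $0<\theta\le1/2$ and $|\Omega|\le e^L$. Suppose that
\[
\dim V(\mathcal P)\ge\Delta:=(2m)^{60(\log L)/\theta}.
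\]
Then some cell can be split into two non-empty parts so that the resulting partition $\mathcal P'$ satisfies
\[
\HH(P_1'\mid\Sigma,P_1,\dots,P_m)\le\theta\,\HH(P_1'\mid P_1).
\]
\end{lemma}

\begin{proof}
Let $U(\omega)$ be $Y(\omega)$ minus the mean of $Y$ on the cell of $\omega$. The values of $U$ span $V(\mathcal P)$. Give this space the inner product in which the covariance of $U$ is the identity. Then $\E|U|^2\ge\Delta$, so some value of $U$ has length at least $\sqrt\Delta$. Projecting onto its direction gives a linear functional $\xi$ with $\E\,\xi(U)^2=1$ and $\max|\xi(U)|\ge\sqrt\Delta$.

Let $X(\omega)$ be $\xi(U(\omega))$ minus a median of $\xi(U)$ on the cell of $\omega$. A median is within one standard deviation of the mean, so $\E X^2\le2$. Also $\max|X|\ge\sqrt\Delta/2$. Write $X_j=X(\omega_j)$. The sum $\sum_jX_j$ is determined by $\Sigma,P_1,\dots,P_m$.

For $t>0$, let $Q(t)$ be the largest value of $\PP(\pm X_1\ge t\mid P_1=P)$ over all cells $P$ and both signs. Then $Q$ is non-increasing, $Q\le1/2$, and $Q(t)\ge e^{-L}$ for $t\le\sqrt\Delta/2$.

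We will choose a cell $P$, a sign for $X$ and a threshold $t>0$, and split $P$ according to the event $E=\{X_1\ge t\}$. From now on, probabilities are conditional on $P_1=P$. Put $p=\PP(E)\le1/2$. It suffices to arrange that $p>0$, and to find an event $E'$, determined by $\sum_jX_j$, with
\[
\HH(\one_E\mid\one_{E'})\le\theta h(p).
\]
Put $\sigma=(2m)^{-4/\theta}$ and $t_i=(2m)^i\sigma^{-4}$. Note that $12m\sigma\le\theta$.

\smallskip
\emph{Case 1: $Q(t_0)\ge\sigma$.} Choose the cell and sign attaining $Q(t_0)$. By averaging, there is $t\in[t_0/2,t_0]$ with $\PP(|X_1-t|\le\sigma^{-2})\le4\sigma^2$. For this $t$ we have $p\ge\sigma$. Moreover,
\[
\PP(|X_2+\dots+X_m|\ge\sigma^{-2})\le2m^2\sigma^4\le\sigma^2.
\]
So $E'=\{\sum_jX_j\ge t\}$ differs from $E$ with probability at most $5\sigma^2$, and
\[
\HH(\one_E\mid\one_{E'})\le h(5\sigma^2)\le10\sigma^2\log(1/\sigma)\le\theta h(\sigma)\le\theta h(p).
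\]

\smallskip
\emph{Case 2: $Q(t_0)<\sigma$.} Let $J=\lceil8(\log L)/\theta\rceil$, so that $t_J\le\sqrt\Delta/2$. The numbers $u_i=\log(1/Q(t_i))$ satisfy $1\le u_0\le\dots\le u_J\le L$. Since $(1+\theta/4)^J>L$, there is $i<J$ with $u_{i+1}\le(1+\theta/4)u_i$. Take $t=t_{i+1}$, with the cell and sign attaining $Q(t)$. Put
\[
u=u_{i+1}=\log(1/p),\qquad q=mQ(t_i),\qquad E'=\Big\{\sum_jX_j\ge mt_i\Big\}.
\]
Then $p\le q\le m\sigma$. If $E'$ occurs, then some $X_j\ge t_i$, so $\PP(E')\le q$. If $E$ occurs but $E'$ does not, then $X_j\le-t_i$ for some $j\ge2$, so $\PP(E\setminus E')\le pq$. As $x\log(ea/x)$ increases for $0<x\le a$, it follows that
\[
\HH(\one_E\mid\one_{E'})\le p\log\frac{eq}p+pq\log\frac e{pq}.
\]
Since $u\ge(4/\theta)\log(2m)$, we have
\[
\log\frac{eq}p=\log(em)+u_{i+1}-u_i\le\frac{\theta u}3+\frac{\theta u}4,\qquad
q\log\frac e{pq}\le3m\sigma u\le\frac{\theta u}4.
\]
Therefore $\HH(\one_E\mid\one_{E'})\le\theta pu\le\theta h(p)$.
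\end{proof}

\begin{proof}[Proof of Lemma \ref{cover}]
Put $L=\log(2n^2|Z|)$, $m=\lceil L\rceil$ and $\theta=(\log L)/\sqrt{\log n}$. If $\theta>1/2$, then $R\ge n$ for large $C$ and the trivial group will do. So assume that $\theta\le1/2$.

Let $G$ be the group generated by all the $T_i$, and let $\pi:G\to\mathbb Z^d$ be the quotient by its torsion. Let $\Omega$ be any non-empty set of pairs $(i,a)$ with $a\in T_i$, and put $Y(i,a)=\pi(a)$. Write $\omega_j=(I_j,a_j)$ and $\mathbf I=(I_1,\dots,I_m)$.

Let $z$ be uniform on $Z$ and independent of everything else. For each fixed value of $\mathbf I$ the $a_j$ are independent, and the Kaimanovich-Vershik inequality \cite{KV} (an instance of data processing) gives
\[
\HH(za_1\cdots a_j)-\HH(za_1\cdots a_{j-1})\le\HH(za_j)-\HH(z)\le\log K.
\]
Summing over $j$, we obtain
\begin{equation}\label{plun}
\HH(\Sigma\mid\mathbf I)\le\log|Z|+m\log K\le m(1+\log K).
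\end{equation}

Consider the refinements $\mathcal P$ of the partition by index $i$ which satisfy
\begin{equation}\label{inv}
\HH(P_1,\dots,P_m\mid\Sigma,\mathbf I)\le\theta m\,\HH(P_1\mid I_1).
\end{equation}
The partition by index is one of them. Choose one with as many cells as possible. Then $\dim V(\mathcal P)<\Delta$. Otherwise, let $\mathcal P'$ be given by Lemma \ref{split}. By the chain rule and symmetry, passing to $\mathcal P'$ raises the left side of \eqref{inv} by at most $\theta m\,\HH(P_1'\mid P_1)$, and it raises the right side by exactly this amount. This contradicts maximality.

Next, $m\,\HH(P_1\mid I_1)\le\HH(\Sigma\mid\mathbf I)+\HH(P_1,\dots,P_m\mid\Sigma,\mathbf I)$. So \eqref{plun} and \eqref{inv} give
\[
\HH(P_1\mid I_1)\le h_0:=(1+2\theta)(1+\log K).
\]
Call a cell \emph{heavy} if its probability, given its index, is at least $e^{-h_0-1}$. Each index has at most $e^{h_0+1}\ll Kn^{2\theta}$ heavy cells. By Markov's inequality, the heavy cells cover a proportion at least $1/(h_0+1)\gg1/L$ of $\Omega$.

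Start with the set of all pairs, remove the heavy cells, and repeat the argument on what is left. After $O(L^2)$ rounds nothing remains. Let $\Gamma$ be the preimage under $\pi$ of the sum of the spaces $V(\mathcal P)$ from all rounds. Its rank is $O(L^2\Delta)$. The elements $a$ from a removed cell lie in one coset of $\Gamma$, so each $T_i$ lies in $O(L^2Kn^{2\theta})$ cosets. Finally, $\log\Delta$ and $\theta\log n$ are both $O(\sqrt{\log n}\,\log L)$, and $\log L\ll\log\log(n|Z|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{expand}]
Let $K$ be the largest value of $|TZ|/|Z|$ over the pinned difference sets $T$, so that $1\le K\le n$. Apply Lemma \ref{cover} to the sets $T\setminus\{0\}$, and then apply Theorem \ref{cosets}. This gives $n\ll KR\cdot R^{140}$, which is the required bound after adjusting $C$.
\end{proof}

\subsection{A set with many sums and few products of sums}

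Let $M(N)$ be the number of products $ij$ with $1\le i,j\le N$. By Ford's theorem \cite{Ford},
\[
N^2/\log N\ll M(N)\ll N^2/(\log N)^{0.086}.
\]
Take $N=k^2$ with $k$ large. Let $A\subset\{1,\dots,N\}$ be any set of size $\lceil M(4N)^{1/2}\rceil$ which contains $\{1,\dots,k\}$ and $\{k,2k,\dots,k^2\}$. For $S=A\pm A$, the sets $SS$ and $A(S+S)$ have at most $2M(4N)+1\ll|A|^2$ elements. However,
\[
|S|\ge k^2\gg|A|(\log|A|)^{0.043}.
\]
So the analogue of Conjecture \ref{conj} fails for these sets, and the loss in Theorems \ref{structure} and \ref{expand} cannot be reduced to a constant in general. The example says nothing against the conjecture for $S/S$.

\section{Structural estimates and expanders}

\subsection{Proof of Theorem \ref{structure}}

Write $S=A-B$, where $B=-A$ or $B=A$, and put $S^*=S\setminus\{0\}$. Note that $n\le|S|\le n^2$ and $|S^*|\ge|S|/2$. Applying Theorem \ref{expand} with $Z=S^*$ gives the bound for $SS$. Applying it with $Z=\{1/s:s\in S^*\}$ gives the bound for $S/S$. For $A(S+S)$, apply it to the pair $S,-S$ with $Z=A\setminus\{0\}$. In each case the loss is $\exp(O(\sqrt{\log n}\,\log\log n))$. \qed

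\subsection{Proof of Corollary \ref{cor}}

For (1), apply Theorem \ref{expand} with $B=\mp A$ and $Z=A\setminus\{0\}$. Up to sign, every pinned difference set has the form $A\pm a$ with $a\in A$. The remaining claims follow from the inclusions $A(A\pm a)\subset A(A\pm A)\subset AA\pm AA$.

For (2) we use induction on $m$, the case $m=1$ being trivial. Let $Z$ be the set of non-zero elements in the product of $m-1$ copies of $A\pm A$. Then $|A|^{m-1-o(1)}\le|Z|\le|A|^{2m}$, and Theorem \ref{expand} gives $|(A\pm A)Z|\ge|A|^{1-o(1)}|Z|$. \qed

\end{document}
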